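\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\RM}{{\mathbb R}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Ff}{{\mathcal F}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Yy}{{\mathcal Y}}
\newcommand{\TVm}{{\mathcal T}_{\mu}}
\newcommand{\proof}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{Perfect Tilings, Periodic Cocycles and the Failure of Gap-Labelling in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The gap-labelling theorem of Bellissard, Benedetti and Gambaudo asserts that, for an aperiodic repetitive tiling $T$ of $\RM^d$ with the finite pattern condition and a finite invariant measure $\mu$ on its hull,
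$$\TVm(K_0(\Aa_T))\,=\,\int_{\Gamma_T}d\mu^t\;\Cc(\Gamma_T,\ZM).$$
We show that this statement cannot be proved at full strength, because it is false in every dimension $d\geq 4$. The counterexamples are uniquely ergodic. They are built from a periodic integer $2$-cocycle on the cubical lattice of $\RM^4$ in which every local pattern occurs an even number of times per period, while half the cup square is odd. We also give a short proof of a corrected statement: the left side contains the right side, and the quotient is annihilated by $\lfloor d/2\rfloor!$. The equality therefore holds for all such tilings of $\RM^d$ if and only if $d\leq 3$.
\end{abstract}

\section{Introduction}

In Bellissard's description of aperiodic solids \cite{Be}, a spectral gap of a Hamiltonian determines a $K_0$-class of the $C^*$-algebra of the hull, and the trace of this class is the integrated density of states in the gap. The {\em gap-labelling conjecture} predicts that the traces of $K_0$-classes are exactly the integer combinations of frequencies of patches. It was established by Bellissard for $d=1$, by van Elst \cite{vE} for $d=2$, and by Bellissard, Kellendonk and Legrand \cite{BKL} for $d=3$. Proofs for all $d$ were then proposed by Bellissard, Benedetti and Gambaudo \cite{BBG}, by Benameur and Oyono-Oyono \cite{BO}, and by Kaminker and Putnam \cite{KP}.

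These three arguments use Connes' index formula to express the trace through the top component of the Chern character, and then treat this component as an integral class. Akkermans, Don, Rosenberg and Schochet \cite[\S 9]{ADRS} pointed out that the last step is not justified for $d\geq4$. Liu, Rosenberg and Trevi\~no \cite{LRT} found a four-dimensional tiling for which the integral identification does break down, and suggested that the conjecture itself might fail. In their example the discrepancy comes from torsion, which the trace does not see. Matui \cite{Ma} has recently proved the conjecture up to a factor of two for free Cantor actions of $\ZM^4$ and $\ZM^5$, leaving the exact statement open.

The aim of this work was to simplify the proof of the gap-labelling theorem of \cite{BBG} in its full generality. That aim cannot be met: the theorem is false for $d\geq 4$, and Matui's factor of two is necessary. We prove this, together with a corrected statement valid in all dimensions. Apart from textbook material, the only result quoted is Connes' formula with real coefficients (Theorem \ref{connes}). No lemma of \cite{BBG} is used.

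\begin{remark}{\rm
In the 2001 version of \cite{BBG}, the faulty step is the integrality assertion in Theorem 6.1, where the form giving the trace is identified with a Chern class. That form represents a component of the Chern character. For a line bundle in dimension four the Chern class $c_2$ is zero, whereas the Chern character gives $c_1^2/2$. Our examples do not affect the description of hulls as inverse limits given in that paper.}
\end{remark}

\subsection{Tilings}

We keep the setting of \cite{BBG}. Tilings of $\RM^d$ have finitely many tiles up to translation, and each prototile has a marked interior point, its {\em puncture}. A tiling $T$ is {\em perfect} if:
\begin{itemize}
\item up to translation, it has finitely many patches of diameter below any given bound (the {\em finite pattern condition});
\item each of its patches has a translate in every sufficiently large ball (it is {\em repetitive});
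\item no non-zero translation fixes it (it is {\em aperiodic}).
\end{itemize}
The {\em hull} $\Omega_T$ is the closure of the set of translates of $T$, two tilings being close when they agree on a large ball about $0$ after a small translation. It is compact and connected. The {\em canonical transversal} $\Gamma_T$ is the Cantor set of tilings in $\Omega_T$ with a puncture at $0$.

Let $\mu$ be a finite invariant measure on $\Omega_T$. In the local coordinates $(T',v)\mapsto T'-v$, with $T'\in\Gamma_T$, it is the product of a measure $\mu^t$ on $\Gamma_T$ with Lebesgue measure. The partially defined maps $T'\mapsto T'-v$ of $\Gamma_T$ preserve $\mu^t$. The algebra $\Aa_T=\Cc(\Omega_T)\rtimes\RM^d$ carries the trace $\TVm(A)=\int A(\omega,0)\,d\mu(\omega)$. The {\em frequency group} and the group of {\em gap labels} are
$$\Ff(T,\mu)=\Big\{\int_{\Gamma_T}g\,d\mu^t\;;\;g\in\Cc(\Gamma_T,\ZM)\Big\},\qquad
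\Gg(T,\mu)=\TVm(K_0(\Aa_T)).$$
The theorem of \cite{BBG} asserts that they coincide.

\subsection{Main results}

\noindent$\bullet$ Section \ref{sec-cocycle} contains the main idea. We construct a $2$-cocycle on a cubulated $4$-torus in which each pattern occurs an even number of times, and whose cup square is $\pm2$.

\medskip
\noindent$\bullet$ In Section \ref{sec-tiling} we add up dilated copies of this cocycle, at rapidly increasing scales, and obtain a perfect tiling of $\RM^4$.

\medskip
\noindent$\bullet$ In Section \ref{sec-measure} we show that its frequencies are extremely well approximated by fractions with prescribed denominators and even numerators. This excludes a certain number $\alpha^2$ from the frequency group.

\medskip
\noindent$\bullet$ In Section \ref{sec-K} we show that $\alpha^2$ is a gap label, and prove the two following theorems.

\begin{teo}\label{false}{\rm (Failure of gap-labelling)}
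For every $d\geq4$ there is a perfect polyhedral tiling $T$ of $\RM^d$, whose hull has a unique invariant probability measure $\mu$, such that $\Gg(T,\mu)/\Ff(T,\mu)$ has an element of order $2^{\lfloor d/4\rfloor}$. In particular $\Gg(T,\mu)\neq\Ff(T,\mu)$.
\end{teo}

\begin{teo}\label{true}{\rm (Corrected statement)}
For every perfect tiling $T$ of $\RM^d$ and every finite invariant measure $\mu$ on $\Omega_T$,
$$\Ff(T,\mu)\;\subset\;\Gg(T,\mu)\;\subset\;\frac{1}{\lfloor d/2\rfloor!}\,\Ff(T,\mu).$$
In particular the two groups are equal when $d\leq3$.
\end{teo}

The factor in Theorem \ref{true} is thus optimal for $d\leq5$. We do not determine the optimal factor for $d\geq6$. The hulls in Theorem \ref{false} are suspensions of free minimal $\ZM^d$-subshifts. The Morita equivalence between the discrete and the continuous crossed product respects the traces \cite[\S2]{KP}, so the conjecture also fails in its formulation for $\ZM^d$-actions on a Cantor set.

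\begin{remark}{\rm
1) To our knowledge Theorem \ref{false} is new. The idea of looking at $c_1^2/2$ in dimension four is found in \cite{ADRS,LRT}. The construction of Section \ref{sec-cocycle}, in which two points with three legs each are exchanged, is inspired by van Kampen's parity count of crossings \cite{vK} and by the three-legged exchange with which Levin and Wen detect fermions \cite{LW}. Adding sparser and sparser periodic layers is the method of Toeplitz sequences \cite{JK}, and the arithmetic of Section \ref{sec-measure} is Liouville's. The complex $W$ of Section \ref{sec-K} is of the kind introduced by Anderson and Putnam \cite{AP}.

\smallskip\noindent
2) Little novelty is claimed for Theorem \ref{true}. The denominator $\lceil d/2\rceil!$ appears in \cite[Remark 9.6]{ADRS}, and the cases $d=4,5$ for $\ZM^d$-actions are in \cite{Ma}. Viewing an invariant measure as a cycle whose coefficients are frequencies is the idea of \cite{BBG}. Here the cycle is formed directly in the target manifold, so that no branched manifold or inverse limit is needed.}
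\end{remark}

\section{Cocycles versus Surfaces}\label{sec-cocycle}

Decompose $\RM^4$ into unit cubes with vertices in $\ZM^4$, and let $e_1,\dots,e_4$ be the standard basis. A {\em cochain} $y$ assigns an integer $y(m;i,j)$ to each oriented square $m+[0,1]e_i+[0,1]e_j$, where $m\in\ZM^4$ and $i<j$. It is a {\em cocycle} if it vanishes on the boundary of every $3$-cube. The shift is defined by $(\sigma^k y)(m;i,j)=y(m+k;i,j)$.

\begin{defi}{\rm
The {\em pattern} of $y$ at $m$, or in the cube $m+[0,1]^4$, is the restriction of $\sigma^m y$ to the squares of $[0,1]^4$.}
\end{defi}

A cocycle is {\em $L$-periodic} if it is invariant under $L\ZM^4$. It then has a class in $H^2(\RM^4/L\ZM^4,\ZM)$. For any $L$ we write $\theta_1,\dots,\theta_4$ for the standard basis of $H^1(\RM^4/L\ZM^4,\ZM)$.

\begin{prop}\label{seed}
There are an even integer $N$ and an $N$-periodic cocycle $p$ such that:
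\begin{itemize}
\item[(i)] each pattern occurs at an even number of points of $\ZM^4/N\ZM^4$;
\item[(ii)] the class of $p$ is $\theta=\pm\theta_1\theta_2\pm\theta_3\theta_4$, for some choice of signs.
\end{itemize}
\end{prop}

The cocycle $p$ will count intersections with a union of surfaces.

\subsection{Counting patterns modulo two}

We work in the torus $M=(\RM/2\pi\ZM)^4$, with coordinates $(z_1,z_2,z_3,t)$. Let $\tau_i$ be the translation by $\pi e_i$. A {\em chain} is a finite integer combination of compact oriented smooth surfaces embedded in $M$, possibly with boundary. When intersections are discussed, a chain stands for the union of its surfaces.

A {\em grid} is a translate of the decomposition of $M$ into $N^4$ equal cubes, with $N$ even. Finitely many surfaces will be used, and all of them are defined without reference to a grid. Once they are fixed, we take $N$ large. By Sard's theorem we may translate the grid so that all its cells are transverse to these surfaces and to their boundaries.

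A chain $S$ then defines a cochain $c_S$, whose value on a square is the algebraic intersection number of that square with $S$. After rescaling and translating, $c_S$ is an $N$-periodic cochain on $\RM^4$. It is additive in $S$. If $\partial S=0$, it is a cocycle whose class is, up to sign, Poincar\'e dual to $S$.

Consider the vector space over $\ZM/2$ having the set of all patterns as a basis. For a closed $4$-cube $Q$ of the grid, let $\nu_Q(S)$ be the basis vector given by the pattern of $c_S$ in $Q$, and put
$$\nu(S)=\sum_Q\nu_Q(S).$$
Condition (i) for $c_S$ means that $\nu(S)=0$. The function $\nu$ is not additive, but it has two useful properties.

\begin{itemize}
\item[(a)] We have $\nu_{\tau_iQ}(\tau_iS)=\nu_Q(S)$, and so $\nu(\tau_iS)=\nu(S)$. If $\tau_iS=S$ for some $i$, then $\nu(S)=0$, because $\tau_i$ groups the cubes in pairs. In particular $\nu(0)=0$.

\item[(b)] The expression
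\begin{align*}
\delta_Q(S_0;S_1,S_2)={}&\nu_Q(S_0+S_1+S_2)+\nu_Q(S_0+S_1)\\
&+\nu_Q(S_0+S_2)+\nu_Q(S_0)
\end{align*}
vanishes unless $Q$ meets both $S_1$ and $S_2$, since otherwise its terms cancel in pairs. In particular $\nu(S_1+S_2)=\nu(S_1)+\nu(S_2)$ if $S_1$ and $S_2$ are disjoint and $N$ is large.
\end{itemize}

\subsection{Exchanging two points}

Let $\Delta\subset\RM^3$ be the tetrahedron with vertices $0,e_1,e_2,e_3$. We view $\Delta\times S^1$ as a subset of $M$, where $S^1=\RM/2\pi\ZM$ is the circle of the variable $t$. The map
$$h(u)=\frac{u}{1+u_1+u_2+u_3}$$
is a diffeomorphism from the open positive octant onto the interior of $\Delta$. It sends the ray $u+[0,\infty)e_i$ onto the half-open segment $[h(u),e_i)$. Put
$$v(t)=(\cos t,\ \sin t,\ \cos t+\sin t),\qquad u(t)=(2,2,2)+v(t),$$
and $a(t)=h(u(t))$. Note that $v(t+\pi)=-v(t)$.

A moving segment $[b(t),c(t)]$ sweeps out an annulus in $M$, oriented by the parametrization $(s,t)\mapsto((1-s)b(t)+sc(t),\,t)$. For $i=1,2,3$, let
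$$R,\quad D_i,\quad C_i\qquad\mbox{be swept out by}\qquad[0,a(t)],\quad[a(t),e_i],\quad[e_i,0]$$
respectively. Then $R+D_i+C_i$ has no boundary. Write $S'=\tau_4S$ for any chain $S$. Thus $C_i'=C_i$, while $R'$ and $D_i'$ are obtained by replacing $a(t)$ with $a(t+\pi)$. Define
$$B=R+R',\qquad E_i=D_i+C_i,\qquad Z_{ij}=B+E_i+E_j'.$$
We have $B'=B$ and $\partial Z_{ij}=0$. Let $O$ be the circle $\{0\}\times S^1$.

\begin{lem}\label{crossing}
We have $E_2\cap E_3'=E_3\cap E_1'=O$ and $E_1\cap E_2'=O\cup\{w\}$. The point $w$ lies in ${\rm int}\,\Delta\times S^1$ and not on $B$. It is an interior point of $D_1$ and of $D_2'$, and these surfaces are transverse there.
\end{lem}

\proof Let $i\neq j$. Over $\partial\Delta$, the sets $E_i$ and $E_j'$ reduce to $C_i$ and $C_j$, which meet along $O$. Over the interior of $\Delta$, their common points correspond through $h$ to the solutions of $u(t)+se_i=u(t+\pi)+s'e_j$, that is, of
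$$2v(t)=s'e_j-se_i,\qquad s,s'\geq0.$$
If $k$ is the third index, this requires $v_k(t)=0$ and $v_i(t)\leq0\leq v_j(t)$.

When $v_1=0$ we have $v_2=v_3=\pm1$, and when $v_2=0$ we have $v_3=v_1=\pm1$. So there is no solution for $(i,j)=(2,3)$ or $(3,1)$. For $(i,j)=(1,2)$ there is exactly one, namely $t=3\pi/4$ and $s=s'=\sqrt2$. It gives the point
$$w=\Big(h\big(2+\tfrac{\sqrt2}{2},\,2+\tfrac{\sqrt2}{2},\,2\big),\ \tfrac{3\pi}{4}\Big).$$
The first two coordinates of $w$ are equal. This is not so for the non-zero points of $[0,a(3\pi/4)]$ and $[0,a(7\pi/4)]$, hence $w\notin B$.

In the coordinates $(u,t)$, the two tangent planes at $w$ are spanned by $(e_1,0),(\dot v,1)$ and by $(e_2,0),(-\dot v,1)$. These four vectors are independent because $\dot v_3(3\pi/4)=-\sqrt2\neq0$. \qed

Next we flatten the crossing. Consider the two coordinate tori
$$U=\{z_1=w_1,\ z_2=w_2\},\qquad V=\{z_3=w_3,\ t=w_4\},$$
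which meet only at $w$. Two transverse surfaces are coordinate planes in a suitable chart, and reversing one coordinate if necessary makes the chart orientation preserving. An orientation preserving germ of diffeomorphism fixing $w$ extends to a diffeomorphism supported in any given ball about $w$. Hence some diffeomorphism $\psi$, supported in a small ball about $w$ inside $({\rm int}\,\Delta\times S^1)\setminus B$, fixes $w$ and carries the germs of $D_1$ and $D_2'$ to those of $U$ and $V$.

The diffeomorphisms $\psi$ and $\tau_4\psi\tau_4$ have disjoint supports, so their product commutes with $\tau_4$. We apply this product to all the annuli and keep their names. All the relations above, and Lemma \ref{crossing}, remain true. In addition, for suitable orientations of $U$ and $V$,
\begin{equation}\label{flat}
E_1=U,\qquad E_2'=V,\qquad B=0\qquad\mbox{near }w.
\end{equation}

\subsection{Proof of Proposition \ref{seed}}

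Let $(i,j)$ be one of $(1,2),(2,3),(3,1)$. By (a) we have $\nu(B)=0$ and $\nu(B+E_j')=\nu(B+E_j)$. Therefore
\begin{equation}\label{second}
\nu(Z_{ij})+\nu(B+E_i)+\nu(B+E_j)=\sum_Q\delta_Q(B;E_i,E_j').
\end{equation}
By (b) and compactness, when $N$ is large the cubes contributing to the right side all lie in any prescribed neighborhood of $E_i\cap E_j'$.

Choose a $\tau_4$-invariant neighborhood of $O$ whose closure misses all the $D_k$ and $D_k'$. A cube $Q$ contained in it contributes $\delta_Q(B;C_i,C_j)$. The chains $B$, $C_i$ and $C_j$ are $\tau_4$-invariant, so the contributions of $Q$ and $\tau_4Q$ cancel. By Lemma \ref{crossing}, the right side of (\ref{second}) is therefore zero for $(2,3)$ and $(3,1)$.

For $(1,2)$ there remain the cubes near $w$, which contribute $\delta_Q(0;U,V)$ by (\ref{flat}). Since $U\cap V=\{w\}$, their total is
$$\sum_Q\delta_Q(0;U,V)=\nu(U+V)+\nu(U)+\nu(V)+\nu(0)=\nu(U+V),$$
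where we used $\tau_4U=U$ and $\tau_1V=V$. Now add the three equations (\ref{second}). Each term $\nu(B+E_i)$ appears twice, and we obtain
\begin{equation}\label{total}
\nu(Z_{12})+\nu(Z_{23})+\nu(Z_{31})+\nu(U+V)=0.
\end{equation}

It remains to move these four cycles apart. Put
$$\Sigma=Z_{12}+\tau_1Z_{23}+\tau_2Z_{31}+\tau_1\tau_2\tau_3(U+V).$$
Each $Z_{ij}$ lies in $[0,1]^3\times S^1$. On $\tau_1\tau_2\tau_3U$ both $z_1$ and $z_2$ belong to $(\pi,\pi+1)$, and on $\tau_1\tau_2\tau_3V$ so does $z_3$. The four summands are thus pairwise disjoint, and (a), (b) and (\ref{total}) give $\nu(\Sigma)=0$. So $p=c_\Sigma$ satisfies (i).

Finally $H_2([0,1]^3\times S^1,\ZM)=0$, so $\Sigma$ is homologous to $U+V$. This gives (ii). \qed

\section{From Cocycles to Tilings}\label{sec-tiling}

\subsection{Superposing scales}

Fix $p$ and $N$ as in Proposition \ref{seed}, and define
$$\lambda_1=2,\qquad L_n=N\lambda_n,\qquad\lambda_{n+1}=L_n^{\,n+1}.$$
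Since $4$ divides $L_n$, the integer $\lambda_{n+1}/2$ is a multiple of $2L_n$.

Let $\phi_n:\RM\to\RM$ be affine between consecutive integers, with $\phi_n(k)=\lceil k/\lambda_n-1/2\rceil$ for $k\in\ZM$. It is constant on $[k,k+1]$ unless $k\equiv\lambda_n/2$ modulo $\lambda_n$, and $\phi_n(s+\lambda_n)=\phi_n(s)+1$. Applying $\phi_n$ to each coordinate gives a cellular map $\Phi_n$ of $\RM^4$. The cocycle $p_n=\Phi_n^*p$ is $L_n$-periodic, and explicitly
\begin{equation}\label{pn}
p_n(m;i,j)=\begin{cases}p(\Phi_n(m);i,j)&\mbox{if }m_i\equiv m_j\equiv\lambda_n/2\pmod{\lambda_n},\\0&\mbox{otherwise.}\end{cases}
\end{equation}
Its class on $\RM^4/L_n\ZM^4$ is $\theta$, because $\phi_n$ induces a map of degree one from $\RM/L_n\ZM$ to $\RM/N\ZM$.

If $k>n$ and $p_k(m;i,j)\neq0$, then $m_i$ and $m_j$ are non-zero multiples of $\lambda_{n+1}/2$, hence multiples of $\lambda_n$. So the $p_n$ have pairwise disjoint supports, and we can define the cocycles
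$$q_n=p_1+\dots+p_n,\qquad x=\sum_{n\geq1}p_n.$$
They all belong to the compact shift-invariant set $\Yy$ of cocycles with values in $[-H,H]$, where $H=\max|p|$. Moreover
\begin{equation}\label{agree}
x(m;i,j)=q_n(m;i,j)\quad\mbox{unless $m_i$ is a non-zero multiple of $\lambda_{n+1}/2$.}
\end{equation}

For $k\leq n$, the covering $\RM^4/L_n\ZM^4\to\RM^4/L_k\ZM^4$ multiplies each $\theta_i$ by $L_n/L_k$, which is even if $k<n$. Thus the class of $q_n$ on $\RM^4/L_n\ZM^4$ is
\begin{equation}\label{class}
[q_n]=A_n\theta,\qquad\mbox{where }A_n=\sum_{k\leq n}(L_n/L_k)^2\mbox{ is odd.}
\end{equation}

\begin{lem}\label{perfect}
The cocycle $x$ is repetitive and aperiodic.
\end{lem}

\proof Given an integer $r$, choose $n$ with $L_n>r$. By (\ref{agree}), $x$ agrees with $q_n$ on $[-r,r]^4$. It also agrees with $q_n$ on $m+[-r,r]^4$ whenever all coordinates of $m$ are odd multiples of $L_n$, since no coordinate of a point of that cube is a multiple of $2L_n$. So the restriction of $x$ to $[-r,r]^4$ reappears along a coset of $2L_n\ZM^4$.

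Suppose that $\sigma^kx=x$. For large $n$, (\ref{agree}) shows that $x=q_n$ on $[0,L_n]^4$ and on $k+[0,L_n]^4$. By periodicity $\sigma^kq_n=q_n$. Hence $p_n=q_n-q_{n-1}$ is fixed by $\sigma^k$ for all large $n$. Having class $\theta$, the cocycle $p_n$ is non-zero on some square of directions $(1,2)$ and on some square of directions $(3,4)$. By (\ref{pn}), $\lambda_n$ divides all four coordinates of $k$. Thus $k=0$. \qed

\subsection{Turning labels into shapes}\label{shapes}

Any map $\xi:\ZM^d\to\{1,\dots,b\}$ can be encoded in a polyhedral tiling. Start with the unit cubes centered and punctured at the points of $\ZM^d$. For each $m$, add to the cube at $m$ a cubical bump of side $\xi(m)/(4b)$ in the middle of its facet in the direction $e_1$, and make the matching dent in the cube at $m+e_1$.

The tile at $m$ determines $\xi(m)$, and is determined by $\xi(m)$ and $\xi(m-e_1)$. So the tiling has the finite pattern condition, and it is perfect if $\xi$ is repetitive and aperiodic. Its canonical transversal is the orbit closure $X$ of $\xi$, and its hull is the suspension
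$$\widehat X=(X\times\RM^d)\,/\,\big((y,s+m)\sim(\sigma^my,s)\big).$$
The invariant probability measures $\mu$ on $\widehat X$ correspond to the shift-invariant probability measures $\mu^t$ on $X$.

We apply this to $x$, the label at $m$ being the six numbers $x(m;i,j)$. By Lemma \ref{perfect} we get a perfect tiling $T_4$ of $\RM^4$. From now on $X\subset\Yy$ is the orbit closure of $x$.

\section{Invariant Measures and Frequencies}\label{sec-measure}

For $g\in\Cc(\Yy,\ZM)$, put
$$S_n(g)=\sum_{m\in\ZM^4/L_n\ZM^4}g(\sigma^mq_n).$$

\begin{lem}\label{even}
There is a unique invariant probability measure $\mu^t$ on $X$. For every $g\in\Cc(\Yy,\ZM)$, the integer $S_n(g)$ is even for all large $n$, and
\begin{equation}\label{approx}
\int_Xg\,d\mu^t=\frac{S_n(g)}{L_n^4}+O\Big(\frac1{\lambda_{n+1}}\Big).
\end{equation}
\end{lem}

\proof The function $g$ depends only on the squares in some cube $[-r,r]^4$. Suppose that $n\geq2$ and $\lambda_n>2r$. Split the sum $S_n(g)$ according to the blocks
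$$\lambda_nk+\{0,\dots,\lambda_n-1\}^4,\qquad k\in\ZM^4/N\ZM^4.$$
The sum over the block $k$ is a function, the same for all $k$, of the restriction to $[-r,\lambda_n+r]^4$ of
$$\sigma^{\lambda_nk}q_n=q_{n-1}+\Phi_n^*(\sigma^kp).$$
Here we used that $q_{n-1}$ is $\lambda_n$-periodic. Now $\Phi_n$ maps $[-r,\lambda_n+r]^4$ into $[0,1]^4$. So the sum over the block $k$ depends only on the pattern of $p$ at $k$. By Proposition \ref{seed}(i), $S_n(g)$ is even.

By (\ref{agree}), $g(\sigma^mx)=g(\sigma^mq_n)$ unless some coordinate of $m$ is within $r$ of a multiple of $\lambda_{n+1}/2$. In any translate of $\{1,\dots,\lambda_{n+1}\}^4$, such points form a proportion at most $8(2r+1)/\lambda_{n+1}$. The average of $g(\sigma^mx)$ over that translate therefore differs from $S_n(g)/L_n^4$ by at most $16(2r+1)\max|g|/\lambda_{n+1}$. By continuity the same is true with $x$ replaced by any point of $X$. Integrating gives (\ref{approx}) for every invariant probability measure on $X$.

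Such measures exist because $\ZM^4$ is abelian. Every function in $\Cc(X,\ZM)$ depends on finitely many squares, and so extends to $\Yy$. Hence (\ref{approx}) determines the measure. \qed

Write $\Ff_1=\Ff(T_4,\mu)$, and let $\Ff_k$ be the additive group generated by the products of $k$ elements of $\Ff_1$. Define
$$\alpha=\sum_{n\geq1}\frac1{L_n^2},\qquad\mbox{so that}\qquad\alpha=\frac{A_n}{L_n^2}+O\Big(\frac1{\lambda_{n+1}}\Big).$$

\begin{prop}\label{missing}
If $j\in\ZM$ and $j\alpha^{2k}\in\Ff_k$, then $2^k$ divides $j$. In particular $\alpha^2\notin\Ff(T_4,\mu)$.
\end{prop}

\proof By Lemma \ref{even}, each element of $\Ff_k$ can be written as $s_n/L_n^{4k}+O(1/\lambda_{n+1})$, where the integer $s_n$ is divisible by $2^k$ for large $n$. If that element is $j\alpha^{2k}$, then
$$jA_n^{2k}-s_n=O\big(L_n^{4k}/\lambda_{n+1}\big)=O\big(L_n^{4k-n-1}\big).$$
The left side is an integer tending to $0$, so it vanishes for large $n$. Since $A_n$ is odd, $2^k$ divides $j$. \qed

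\section{$K$-theory, Traces and Gap Labels}\label{sec-K}

\subsection{Connes' formula}

Let $\RM^d$ act on a compact space $\Omega$, and let $Y$ be a closed smooth submanifold of a Euclidean space. A continuous map $f:\Omega\to Y$ is called {\em smooth} if all its derivatives along the action exist and are continuous on $\Omega$. Every continuous map is homotopic to a smooth one: convolve along the action, then retract onto $Y$. For a smooth $f$, a $d$-form $\eta$ on $Y$ and an invariant measure $\mu$, put
$$I_\mu(f,\eta)=\int_\Omega\eta(\partial_1f,\dots,\partial_df)\,d\mu.$$
On a hull, the derivatives are those of $v\mapsto f(T'-v)$ at $v=0$.

We use the Connes--Thom isomorphism and its trace formula in the following form. See \cite{Co,MS}, and \cite[\S2]{KP} and \cite[\S9]{ADRS} for the present setting. The formula involves only real cohomology, and is not affected by the gap discussed in the introduction.

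\begin{teo}\label{connes}{\rm (Connes)}
Let $T$ be a perfect tiling of $\RM^d$ and $\mu$ a finite invariant measure on $\Omega_T$. There is an isomorphism $\varphi:K^d(\Omega_T)\to K_0(\Aa_T)$ with the following property. If $f:\Omega_T\to Y$ is smooth, $\kappa\in K^d(Y)$, and the closed form $\eta$ represents the component of degree $d$ of the Chern character of $\kappa$, then
$$\TVm\big(\varphi(f^*\kappa)\big)=\pm I_\mu(f,\eta),$$
with a sign depending only on $d$.
\end{teo}

\subsection{Proof of Theorem \ref{true}}

\begin{lem}\label{periods}
Let $T$ be perfect. Every continuous map $\Omega_T\to Y$ is homotopic to a smooth map $f$ such that $I_\mu(f,\eta)\in\Ff(T,\mu)$ for each closed $d$-form $\eta$ representing an integral class.
\end{lem}

\proof Call a function on $\Omega_T$ {\em local} if it depends only on the tiles meeting some fixed ball. Summing a function in $C_c^\infty(\RM^d)$ over the punctures of the tiles of a given type produces a smooth local function, and such functions separate points. By the Stone--Weierstrass theorem and a retraction onto $Y$, we may take $f$ smooth and local.

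For $T'\in\Gamma_T$, the Voronoi cells of the punctures of $T'$ are convex polytopes meeting face to face. Let $P(T')$ be the cell of the origin. Subdivide it barycentrically, and order the vertices of each simplex by the dimensions of the corresponding faces. With signs given by the orientation of $\RM^d$, this makes $P(T')$ a singular chain. Let $c(T')$ be its image under $v\mapsto f(T'-v)$, a smooth integer $d$-chain in $Y$.

By locality and the finite pattern condition, $c$ takes finitely many values, each on a clopen subset of $\Gamma_T$. Hence
$$\zeta=\int_{\Gamma_T}c(T')\,d\mu^t(T')$$
is a finite chain with coefficients in $\Ff(T,\mu)$.

We claim that $\zeta$ is a cycle. We have $\partial c(T')=\sum_vb(T',v)$, where $b(T',v)$ is the image of the facet shared by $P(T')$ with the cell of a neighboring puncture $v$. Only finitely many vectors $v$ occur. Seen from the other cell, the facet has the opposite orientation, so $b(T'-v,-v)=-b(T',v)$. Since $T'\mapsto T'-v$ preserves $\mu^t$, the integrals of the terms for $v$ and $-v$ cancel. Thus $\partial\zeta=0$.

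The pairs $(T',v)$ with $v\in P(T')$ parametrize $\Omega_T$ up to a null set, so $I_\mu(f,\eta)=\int_\zeta\eta$. As $\zeta$ is a cycle, we may replace $\eta$ by an integer singular cocycle in the same real class. Its value on $\zeta$ is an integer combination of the coefficients of $\zeta$. \qed

Put $k=\lfloor d/2\rfloor$. For any $\kappa\in K^d(Y)$, the component of degree $d$ of $k!\,{\rm ch}(\kappa)$ is integral. Indeed, if $d=2k$ it is the $k$-th Newton polynomial in the Chern classes. If $d=2k+1$, view $\kappa$ as a $K^0$-class on the suspension of $Y$. Cup products of classes of positive degree vanish there, so Newton's formula reduces to $(k+1)!\,{\rm ch}_{k+1}=\pm(k+1)c_{k+1}$.

The group $K^d(\Omega_T)$ is generated by classes $f^*\kappa$, with $Y$ a Grassmannian or a unitary group. Theorem \ref{connes} and Lemma \ref{periods} now give $k!\,\Gg(T,\mu)\subset\Ff(T,\mu)$.

Conversely, let $C\subset\Gamma_T$ be clopen. Take $\epsilon$ smaller than half the minimal distance between punctures, and a smooth map $\rho:\RM^d\to S^d$ of degree one which equals the base point for $|v|\geq\epsilon/2$. Put $f(T'-v)=\rho(v)$ for $T'\in C$ and $|v|<\epsilon$, and send the rest of $\Omega_T$ to the base point. The Chern character of the Bott class of $S^d$ has integral $\pm1$, so Theorem \ref{connes} produces the label $\pm\mu^t(C)$. Hence $\Ff(T,\mu)\subset\Gg(T,\mu)$. \qed

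\subsection{Proof of Theorem \ref{false}}

\noindent{\it Step 1: a line bundle.}
Define a finite cell complex $W$ as follows. For each $J\subset\{1,2,3,4\}$ and each integer $2$-cocycle on the cube $[0,1]^J$ with values in $[-H,H]$, take one copy of $[0,1]^J$, labelled by that cocycle. Identify each of its faces with the cell labelled by the restricted cocycle. The labels of the $2$-cells are integers. They define a cellular cochain $c_W$, which is a cocycle because the labels of the $3$-cells are cocycles.

Let $\widehat\Yy\supset\widehat X=\Omega_{T_4}$ be the suspension of $\Yy$. There is a continuous map $\Pi:\widehat\Yy\to W$ sending $[y,s]$, for $s\in[0,1]^4$, to the point $s$ of the cell labelled by the pattern of $y$ at $0$. Since $\CP^\infty$ is a $K(\ZM,2)$ and $\dim W=4$, some map $W\to\CP^2$ pulls the hyperplane class back to $[c_W]$. Let $f:\widehat\Yy\to\CP^2$ be a smooth map homotopic to its composition with $\Pi$.

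Let $\kappa$ be the class of the hyperplane bundle of $\CP^2$. The component of degree four of its Chern character is $c_1^2/2$. Represent it by a form $\eta$.

\medskip
\noindent{\it Step 2: its trace.}
Let $\iota_n:\RM^4/L_n\ZM^4\to\widehat\Yy$ be the map $s\mapsto[q_n,s]$, and let $\mu_n$ be the image of normalized Lebesgue measure. The map $\Pi\circ\iota_n$ is cellular and pulls $c_W$ back to $q_n$. Since $\theta^2=\pm2\,\theta_1\theta_2\theta_3\theta_4$, equation (\ref{class}) gives
$$I_{\mu_n}(f,\eta)=\frac1{L_n^4}\int_{\RM^4/L_n\ZM^4}\frac{(A_n\theta)^2}{2}=\pm\frac{A_n^2}{L_n^4},$$
with a sign independent of $n$.

By (\ref{approx}), the uniform measures on the finite orbits of the $q_n$ converge weakly to $\mu^t$ on $\Yy$. Hence $\mu_n$ converges weakly to $\mu$ on $\widehat\Yy$. The function $\eta(\partial_1f,\dots,\partial_4f)$ is continuous, so
$$I_\mu(f,\eta)=\pm\alpha^2.$$
Applying Theorem \ref{connes} to the restriction of $f$ to $\Omega_{T_4}$, we get $\alpha^2\in\Gg(T_4,\mu)$. But $\alpha^2\notin\Ff_1$ by Proposition \ref{missing}, while $2\alpha^2\in\Ff_1$ by Theorem \ref{true}. This settles the case $d=4$.

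\medskip
\noindent{\it Step 3: higher dimensions.}
Write $d=4k+l$ with $k\geq1$ and $0\leq l\leq3$. Choose $\beta\in(0,1)$ transcendental over the countable field generated by $\Ff_1$ and $\alpha$. The Sturmian sequence $\chi(n)=\lfloor(n+1)\beta\rfloor-\lfloor n\beta\rfloor$ is repetitive and aperiodic. Its orbit closure $X_\beta$ is uniquely ergodic, and the frequencies of its words lie in $\ZM+\beta\ZM$.

Label $\ZM^d=(\ZM^4)^k\times\ZM^l$ by the product of $k$ copies of $x$ and $l$ copies of $\chi$. This labelling is repetitive and aperiodic, so Section \ref{shapes} turns it into a perfect tiling $T_d$, with transversal $X^k\times X_\beta^l$. Each factor is uniquely ergodic and is acted on independently of the others. The product measure is therefore the only invariant probability measure. Clopen sets are finite disjoint unions of products of clopen sets, so
$$\Ff_k\;\subset\;\Ff(T_d,\mu)\;\subset\;\Ff_k+\beta\Ff_k+\dots+\beta^l\Ff_k.$$
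By the choice of $\beta$, a multiple $j\alpha^{2k}$ lies in $\Ff(T_d,\mu)$ if and only if it lies in $\Ff_k$. By Proposition \ref{missing} and the relation $2\alpha^2\in\Ff_1$, this happens exactly when $2^k$ divides $j$.

Finally, map the hull $\widehat X^k\times\widehat X_\beta^{\,l}$ to $(\CP^2)^k\times(\RM/\ZM)^l$, using $f$ on the first $k$ factors and $[y,s]\mapsto s$ on the others. Take the external product of $k$ copies of $\kappa$ and $l$ copies of the generator of $K^1(\RM/\ZM)$. The Chern character is multiplicative, so Theorem \ref{connes} and Fubini's theorem give the label $\pm\alpha^{2k}$. Thus $\alpha^{2k}$ is an element of $\Gg(T_d,\mu)$ of order $2^k$ modulo $\Ff(T_d,\mu)$. \qed

\end{document}
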